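\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bL}{\mathbf L}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Conj}{Conj}
\DeclareMathOperator{\ver}{ver}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Non-abelian $p$-adic $L$-functions and Artin formalism]{Non-abelian $p$-adic $L$-functions and Artin formalism; the $GL_2$ main conjecture.}
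\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

We show that, for pro-$p$ extensions unramified outside $p$ and under mild conditions, the congruences between abelian $p$-adic $L$-functions that non-commutative Iwasawa theory requires are consequences of Artin formalism. The argument applies to any motive and uses no $q$-expansion principle. It rests on an integral induction theorem for class functions on the Galois group of a number field. Our main application concerns an ordinary elliptic curve $E$ with integral $j$-invariant and without complex multiplication. We prove that the $GL_2$ main conjecture for $\Q(E[p^\infty])/\Q(E[p])$, including the existence of the $p$-adic $L$-function, follows from modularity, the vanishing of $\mu$, and the classical one-variable main conjecture for the twists of $E$. No congruence has to be assumed.

\section{Introduction}

The main conjecture of \cite{CFKSV,FK} predicts an element in $K_1$ of a localized Iwasawa algebra that interpolates the Artin twists of a critical $L$-value and is a characteristic element of a Selmer complex. The strategy of Burns and Kato (see \cite{Kato}) divides the problem in two. One must prove commutative main conjectures over the intermediate fields, and one must prove congruences between the corresponding abelian $p$-adic $L$-functions. For the Tate motive over totally real fields the second step was carried out by Ritter and Weiss \cite{RW1,RW2} and by Kakde \cite{Kakde}, using Hilbert Eisenstein series.

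For other motives the second step has been treated case by case. The simplest of the congruences, the torsion congruences, were proved by Bouganis \cite{B1,B2} for elliptic curves with complex multiplication and, under a condition on the Petersson norm, for definite unitary groups in two variables. Kim \cite{Kim} proved them for $p$-adic Hecke $L$-functions. The division tower of a curve with complex multiplication is treated in \cite{BV}. Without complex multiplication there are weak congruences over false Tate curve extensions \cite{B3,DW} and numerical results \cite{DD}. We know of no result that supplies the required congruences in a $GL_2$-extension. Almost none of the fields in such an extension are totally real or CM, so there are no $q$-expansions to compare.

The aim of this work is to dispose of the second step for all motives at once, for pro-$p$ extensions unramified outside $p$. This is the ramification condition of \cite{B1}.

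\textbf{The general setting of this work:} Let $p$ be an odd prime and $F$ a number field. Throughout we assume one of the following.
\begin{enumerate}
\item[(a)] No completion of $F$ at a place above $p$ contains $\mu_p$.
\item[(b)] The field $F$ contains $\mu_p$, and $p\ge5$.
\end{enumerate}
Case (a) holds when $p$ is unramified in $F$, as in \cite{B1}. Case (b) is the case of division fields.

Let $F(p)$ be the maximal pro-$p$ extension of $F$ and $\cG=\Gal(F(p)/F)$. The letter $S$ denotes a finite set of finite places containing those above $p$, and $\cG_S$ is the largest quotient of $\cG$ unramified outside $S$. Let $\kappa:\cG\to\Gamma\cong\Z_p$ be the cyclotomic quotient. Put $W=W(\overline{\mathbb F}_p)$ and $\Lambda=W[[\Gamma]]$, and let $\iota$ be the involution of $\Lambda$ that inverts $\Gamma$. We write $\Frob_v$ for a geometric Frobenius element.

A \emph{family of $p$-adic $L$-functions} consists of a set $S_0$, polynomials $P_v\in1+XW[X]$ for $v\notin S_0$, and elements $\cL_S(\sigma)\in\Lambda[1/p,\mu_{p^\infty}]$, one for each $S\supset S_0$ and each Artin representation $\sigma$ of $\cG_S$, with the following properties.
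\begin{enumerate}
\item[(L1)] We have $\cL_S(\sigma\oplus\sigma')=\cL_S(\sigma)\cL_S(\sigma')$ and, for $v\notin S$,
\[\cL_{S\cup\{v\}}(\sigma)=\det P_v\big((\sigma\kappa)(\Frob_v)\big)\,\cL_S(\sigma).\]
\item[(L2)] For each open $H\subset\cG$ there is an integer $m(H)$ such that, for each $S\supset S_0$ containing the places ramified in $F(p)^H$, some measure $\theta$ on the abelianized image of $H$ in $\cG_S$, with values in $p^{-m(H)}W$, satisfies $\cL_S(\Ind_H^{\cG}\chi)=\int\chi\kappa\,d\theta$ for all characters $\chi$ of finite order.
\end{enumerate}
These are the abelian $p$-adic $L$-functions expected of an ordinary motive, with periods compatible with induction. Denominators are allowed, and they may grow arbitrarily with the field.

We call a quotient $G$ of $\cG$ \emph{admissible} if it is a $p$-adic Lie group, is unramified outside $p$, and surjects onto $\Gamma$ through $\kappa$. Put $\Lambda(G)=W[[G]]$ and let $\fS$ be the canonical Ore set of \cite{CFKSV}. For $\xi\in K_1(\Lambda(G)_\fS)$ we write $\Phi_\sigma(\xi)$ for the determinant of $\xi$ in the representation $\sigma\kappa$, as in \cite[\S3]{CFKSV}. If $\dim G=1$, the same definition applies to the $p$-adic completion $\widehat{\Lambda(G)_\fS}$.

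\textbf{The case of elliptic curves:} Let $E/F$ be an elliptic curve with good ordinary reduction above $p$. Assume that it is modular, that is, attached to a cuspidal representation of $GL_2(\mathbb A_F)$ of weight two with the same local factors. Let $S_0$ consist of the places above $p$ and the bad places. Fix an isomorphism $\C\cong\C_p$ and a period $\Omega\in\C^\times$.

For a local Weil--Deligne representation $r$ put $r^*=r^\vee(1)$ and $\gamma(r)=\varepsilon(r,0)L(r^*,0)/L(r,0)$, formed with the standard additive character and the self-dual measure. For $v\mid p$ let $\alpha_v$ be the unit root of Frobenius, and let $r_v$ be the unramified character with $r_v(\Frob_v)=\alpha_v/Nv$. By Proposition \ref{symbols} there are elements $\cL_S(\sigma)\in\C_p\otimes_W\Lambda$ whose value at each character $\eta$ of $\Gamma$ of finite order is
\begin{equation}\label{interp}
\Omega^{-\dim\sigma}\,L_S(E/F,\sigma\eta,1)\prod_{v\mid p}\gamma(r_v\otimes\sigma\eta)^{-1}.
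\end{equation}
This is the shape of interpolation formula prescribed in \cite{FK}.

Let $T=T_pE$, with ordinary lines $T_v^+$. For a quotient $G$ of $\cG_S$ put $\mathbb T=T\otimes\Z_p[[G]]$ and
\[
C_S(G)=\mathrm{Cone}\Big(R\Gamma(\mathcal O_{F,S},\mathbb T)\to\bigoplus_{v\mid p}R\Gamma(F_v,\mathbb T/\mathbb T_v^+)\oplus\bigoplus_{v\in S,\,v\nmid p}R\Gamma(F_v,\mathbb T)\Big)[-1].
\]
Define $C_S(\sigma)$ in the same way from $T\otimes\sigma\kappa$. The cyclotomic main conjecture of Mazur and Greenberg for the twists of $E$, in its $S$-imprimitive form, reads as follows.
\begin{enumerate}
\item[(MC)] For every $S\supset S_0$ and every Artin representation $\sigma=\Ind_H^\cG\chi$ of $\cG_S$ induced from a character, the cohomology of $C_S(\sigma)$ is torsion and $\cL_S(\sigma)$ generates its characteristic ideal in $\Lambda[\chi]$.
\end{enumerate}
This concerns one power series in one variable at a time, and only up to a unit.

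\textbf{The Main Theorems:} The first theorem gives the object at which the programme of \cite{B1} is aimed, for an arbitrary family.

\begin{thm}\label{main1}
Let $\cL$ be a family such that every $\cL_S(\Ind_H^\cG1)$ lies in $\Lambda\setminus p\Lambda$. Let $G$ be admissible of dimension one and put $B=\widehat{\Lambda(G)_\fS}$. In case (b), assume also a functional equation $\iota\cL_{S_0}(\sigma^\vee)=\Phi_\sigma(x)\cL_{S_0}(\sigma)$ on the Artin representations of $G$, with some $x\in B^\times$. Then there is $\xi\in K_1(B)$ with $\Phi_\sigma(\xi)=\cL_{S_0}(\sigma)$ for all Artin representations $\sigma$ of $G$.
\end{thm}

If the measures in (L2) are integral, it suffices to assume $\cL_{S_0}(1)\notin p\Lambda$. Indeed, characters of $p$-power order are trivial modulo the maximal ideal, and one ascends in cyclic steps of degree $p$.

\begin{thm}\label{main2}
Let $E/F$ be as above and let $G$ be admissible.
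\begin{enumerate}
\item Suppose that $\dim G=1$, and that for every finite $L\subset F(p)$ the cyclotomic $p$-adic $L$-functions $\cL_S(\Ind_L^F1)$ of $E/L$ lie in $\Lambda\setminus p\Lambda$. Then the conclusion of Theorem \ref{main1} holds.
\item Let $G$ have any dimension. Suppose that the dual Selmer group of $E$ over $F^{\mathrm{cyc}}$ is finitely generated over $\Z_p$, and that {\rm(MC)} holds. Then there is $\xi\in K_1(\Lambda(G)_\fS)$ such that
\[
\Phi_\sigma(\xi)=\cL_{S_0}(\sigma)\ \text{ for all Artin representations $\sigma$ of $G$},\qquad \partial\xi=[\Lambda(G)\otimes C_{S_0}(G)].
\]
\end{enumerate}
\end{thm}

The conclusion of (2) is the non-commutative main conjecture in the form given by Fukaya and Kato, who compare it with that of \cite{CFKSV} in \cite[\S4.3]{FK}.

Let $E/\Q$ have integral $j$-invariant, no complex multiplication, and good ordinary reduction at $p\ge5$. Put $F=\Q(E[p])$. Then $E/F$ has good reduction everywhere, so $G=\Gal(\Q(E[p^\infty])/F)$ is admissible. By Serre's theorem it is open in $GL_2(\Z_p)$. Thus (2) reduces the $GL_2$ main conjecture for this extension to statements of classical Iwasawa theory.

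\textbf{What is not proved:} We do not prove (MC), the vanishing of $\mu$, or modularity over $F$. Theorem \ref{main2} therefore does not give an unconditional case of the $GL_2$ main conjecture. We treat only pro-$p$ groups, and we exclude tame ramification, hence the division towers of curves with non-integral $j$-invariant. Remark \ref{sharp} shows that Theorem \ref{main1} is false without some condition on tame ramification.

\textbf{Strategy of the proof:} A character that is unramified outside $p$ usually has roots of every $p$-power order, once auxiliary ramification is allowed. On the fixed points of a $p$-group the norm is a power map. Together these facts let us replace, on the fixed points, a function on the abelianization of a subgroup by a function that comes from the larger group. The difference is induced from smaller subgroups.

Iterating gives Theorem \ref{induction}: every integer-valued class function is a sum of functions induced from abelian quotients, compatibly with the Adams operations. The group logarithm of Oliver and Taylor then produces an element of $K_1$, up to roots of unity. We remove these by the torsion congruences in case (a), and by the functional equation in case (b).

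The division into a logarithmic part and a torsion part is that of Ritter and Weiss. Induction formulae for \emph{characters} that commute with the Adams operations are due to Snaith \cite{Snaith} and Boltje \cite{Boltje}. They hold in every finite group, whereas the statement for integer-valued class functions does not. Induction from trivial intersection sets goes back to Brauer and Suzuki. The limit over auxiliary characters in Lemma \ref{gauss} is in the spirit of \cite{Wiles} and \cite{KN}.

\textbf{Organization of the article:} In section 2 we construct the auxiliary characters and remove the denominators. Section 3 contains the induction theorem and section 4 the congruences. In section 5 we prove the main theorems. The appendix collects what we need about the group logarithm.

\section{Divisible characters.}

In sections 2 to 4 we fix a \emph{finite} quotient $G$ of $\cG$, unramified outside $p$. For an open subgroup $H\subset\cG$ let $X(H)$ be its group of characters of finite order. For a quotient $Q$ of $\cG$ let $H(Q)$ be the image of $H$ in $Q$. We call $\chi\in X(H)$ \emph{divisible} if it is a $p^k$-th power in $X(H)$ for every $k$.

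\begin{lem}\label{grunwald}
Let $L=F(p)^H$ and $\chi\in X(H)$. If every local component $\chi_w$ is trivial on $\mu_{p^\infty}(L_w)$, then $\chi$ is divisible.
\end{lem}
\begin{proof}
This is classical, see \cite[Ch.~X]{AT}. Since $p$ is odd, an element of $L^\times$ that is everywhere locally a $p^k$-th power is a $p^k$-th power. Hence the $p^k$-torsion of the idele class group is the image of $\prod_w\mu_{p^k}(L_w)$, and $\chi$ kills it. The $p^k$-th power map of the idele class group is proper, so $\chi$ is a $p^k$-th power by Pontryagin duality.
\end{proof}

\begin{lem}\label{delta}
There is a finite abelian quotient $\Delta$ of $\cG$, unramified outside $p$, such that
\begin{enumerate}
\item all characters of $\Delta$ are divisible in $X(\cG)$;
\item if $H$ contains the kernel of $\cG\to G\times\Delta$ and $H(\Delta)$ is cyclic, then all linear characters of $H(G)$ are divisible in $X(H)$.
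\end{enumerate}
\end{lem}
\begin{proof}
A character of $H(G)$ is unramified outside $p$, so in Lemma \ref{grunwald} only the places $w\mid p$ matter. In case (a) we have $\mu_{p^\infty}(L_w)=1$ at these places, and we take $\Delta=1$.

In case (b), let $K$ be the compositum of the $\Z_p$-extensions of $\Q(\mu_p)$. Then $\Gamma'=\Gal(FK/F)$ is free over $\Z_p$ of rank at least $(p+1)/2\ge3$. Since $\Q(\mu_p)$ has only one place above $p$, its inertia group in $K/\Q(\mu_p)$ is open. So there is $c$ such that the decomposition group of each $v\mid p$ in $\Gamma'$ contains $p^c\Gamma'$. Take $\Delta=\Gamma'/p^a\Gamma'$ with $p^a\ge p^{3c}|G|^2$. Then (1) is clear.

Let $H$ be as in (2), with fixed field $L$, and let $L_1\subset L$ be the fixed field of the preimage of $H(G)$. Let $w\mid v\mid p$, and put $\mu=\mu_{p^\infty}(L_w)$ and $L'=L_{1,w}(\mu)$. As $|H(\Delta)|\le p^a$, we have $[L_w:F_v]\ge p^{3(a-c)-a}$. The Galois group of $F_v(\mu)/F_v$ is a cyclic subquotient of $G\times\Delta$, so $[L':F_v]\le|G|p^a$. Hence $[L_w:L']$ is a power of $p$ that is at least $|G|$.

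The norm to $L_{1,w}$ of an element of $\mu$ is therefore a $|G|$-th power. A character of $H(G)$ comes from $L_1$ and has order dividing $|G|$, so its component at $w$ is trivial on $\mu$.
\end{proof}

\textbf{Frames:} Fix $\Delta$. Let $N$ be the kernel of $\cG\to G\times\Delta$, and let $\cH$ be the finite set of subgroups of $\cG$ containing $N$. Put $K_j=j(j+1)/2$, and let $K=K_n$ for some $n\geq1$ with $p^n\ge[\cG:N]$.

A \emph{frame} is a collection of finite subgroups $Y_H\subset X(H)$, for $H\in\cH$, such that
\begin{enumerate}
\item[(F1)] the collection is stable under conjugation, restriction, and composition with transfer maps;
\item[(F2)] $Y_\cG$ contains the characters of $\Delta$;
\item[(F3)] if $H(\Delta)$ is cyclic, every linear character of $H(G)$ is a $p^K$-th power in $Y_H$.
\end{enumerate}
We write $A_H$ for the finite abelian quotient of $H$ dual to $Y_H$.

\textbf{Systems of units:} Let $R$ be a complete discrete valuation ring of characteristic zero with uniformizer $p$, equipped with a lift $\Fr$ of Frobenius. The ring $R_\infty=R[\mu_{p^\infty}]$ is a valuation ring, with maximal ideal $\mathfrak m$. We write $\Rep$ for the group of virtual Artin characters. Every irreducible Artin character of a pro-$p$ group is induced from a linear one.

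Let $f:\Rep(\cG_S)\to R_\infty^\times$ be a homomorphism that commutes with $\Gal(R_\infty/R)$. Let $H\subset\cG$ be the preimage of an open subgroup of $\cG_S$, and $A$ a finite abelian quotient of that subgroup. There is a unique $f_{H,A}\in R[1/p][A]$ with $\chi(f_{H,A})=f(\Ind_H^\cG\chi)$ for all characters $\chi$ of $A$. We call $f$ a \emph{system of level $S$ with bound $m$} if always $p^{m(H)}f_{H,A}\in R[A]$.

For $w\in R[G]^\times$, the function $\Det(w):\sigma\mapsto\det\sigma(w)$ on $\Rep(G)$ extends to a system with bound $0$. To see this, lift $w$ to the completed group ring of $\cG_S$. Then $f_{H,A}$ is the determinant of the lift on the free $R[A]$-module $\Ind_H^\cG R[A]$. So we may divide a system by a determinant without changing its bound.

\begin{lem}\label{gauss}
Given $r,b,m$ there is $k$, independent of $R$, with the following property. If all character values of $x\in R[(\Z/p^{b+k})^r]$ lie in $p^mR_\infty$, then the image of $x$ in $R[(\Z/p^b)^r]$ is divisible by $p^m$.
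\end{lem}
\begin{proof}
The ring $R$ is the completion of a free $\Z_p$-module, so by taking coordinates we may assume $R=\Z_p$. Suppose that no $k$ works. Lift the counterexamples to the compact ring $\Z_p[[\Z_p^r]]=\Z_p[[X_1,\dots,X_r]]$, and let $x$ be the limit of a subsequence. Then $p^m\nmid x$, but $p^m$ divides the value of $x$ at every character of finite order. After dividing by a power of $p$, we have $\bar x\ne0$ in $\Fp[[X_1,\dots,X_r]]$, while all these values are divisible by $p$.

For $e_1\gg\dots\gg e_r$ the series $\bar x(t^{p^{e_1}},\dots,t^{p^{e_r}})$ is non-zero, because the lexicographically least monomial of $\bar x$ has strictly least weight. Let $\zeta$ have order $p^s$, and identify $\Z_p[\zeta]/p$ with $\Fp[t]/(t^{p^{s-1}(p-1)})$ by $t=\zeta-1$. Modulo $p$, the value of $x$ at $X_i=\zeta^{p^{e_i}}-1$ is the image of this series. It is non-zero for large $s$, a contradiction.
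\end{proof}

\begin{prop}\label{frame}
Given $G$ and a bound $m$, there are a frame and a set $S_1$ with the following property. For every $R$ and every system $f$ of level $S\supset S_1$ with bound $m$, the elements $f_H:=f_{H,A_H}$ lie in $R[A_H]^\times$ for all $H\in\cH$.
\end{prop}
\begin{proof}
Let $k\ge0$. By Lemma \ref{delta}, each character occurring in (F3) has a $p^K$-th root that is itself a $p^k$-th power. Take the frame generated by these roots and the characters of $\Delta$. By the double coset formula, $Y_H$ is generated by the characters obtained from these by one conjugation, one restriction and one transfer. So $Y_H$ has $r$ generators, each of order dividing $p^b$ and each a $p^k$-th power in $X(H)$, where $r$ and $b$ do not depend on $k$.

Now choose $k$ as in Lemma \ref{gauss} for $r$, $b$ and $\max_{H\in\cH}m(H)$. Choose $p^k$-th roots of the generators, and let $S_1$ contain all places below those where one of them ramifies. These roots define a homomorphism $H\to(\Z/p^{b+k})^r$, with image $A$ say, whose reduction modulo $p^b$ has image $A_H$. Lemma \ref{gauss}, applied to a suitable multiple of $f_{H,A}$, gives $f_H\in R[A_H]$. This ring is local and the augmentation of $f_H$ is a unit.
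\end{proof}

\section{An induction theorem.}

Fix a frame. For a class function $\phi$ put $(\psi^n\phi)(h)=\phi(h^n)$. For $H\in\cH$, let $\cA(H)$ be the group of class functions $\phi:H\to\Z$ for which there are finitely many $H_j\in\cH$ contained in $H$, and functions $\beta_j:A_{H_j}\to\Z$, such that
\begin{equation}\label{adams}
\psi^n\phi=\sum_j\Ind_{H_j}^H\psi^n\beta_j\qquad\text{for all }n\ge1.
\end{equation}

\begin{thm}\label{induction}
Every class function $\cG/N\to\Z$ lies in $\cA(\cG)$.
\end{thm}

\begin{lem}\label{TI}
Let $V'\subset V$ be in $\cH$. Let $U\subset V'$ be stable under conjugation by $V'$, and suppose that $xUx^{-1}\cap U=\emptyset$ for $x\in V\setminus V'$. If $\phi\in\cA(V')$ is supported on $U$, then $\Ind_{V'}^V\phi\in\cA(V)$. This function agrees with $\phi$ on $U$ and vanishes off the conjugates of $U$.
\end{lem}
\begin{proof}
If $h\in V$ and $h^n\in U$, then $h$ commutes with an element of $U$, so $h\in V'$. Hence $\psi^n$ commutes with extending $\phi$ by zero, and $\psi^n\Ind\phi=\Ind\psi^n\phi$. The first assertion follows by transitivity of induction. The second is immediate.
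\end{proof}

\begin{proof}[Proof of Theorem \ref{induction}]
Choose surjections $G=G_s\to\dots\to G_0=1$ with central kernels, and let $Q_i$ be the image of $\cG$ in $G_i\times\Delta$. We prove the following by induction on $i$.
\begin{quote}
$(*_i)$ If $H\in\cH$, $\alpha$ is a class function on $H(Q_i)$, and $\beta$ is a function on $A_H$, then $\alpha\beta\in\cA(H)$.
\end{quote}
All functions take values in $\Z$. The theorem is a case of $(*_s)$. By (F1) and (F2), a function on $H(\Delta)$ is a function on $A_H$, and this gives $(*_0)$.

Assume $(*_i)$, and let $\alpha$ be a class function on $H(Q_{i+1})$. We may suppose that $\alpha$ is supported above the conjugacy class of one element $q\in H(Q_i)$. Let $U\subset H$ be the preimage of $q$. By Lemma \ref{TI} we may replace $H$ by the preimage of the centralizer of $q$, and $\alpha$ by $1_U\alpha$. Thus $q$ is central in $H(Q_i)$.

Let $H_0\subset H$ be the preimage of $\langle q\rangle$. It is normal in $H$, and $H/H_0$ acts on $A=A_{H_0}$. The groups $H_0(\Delta)$ and $H_0(G_i)$ are cyclic, so $H_0(G_{i+1})$ is abelian. By (F3) it is a quotient of $A/A[p^K]$. On $U$ the component in $\Delta$ is constant. Hence $\alpha=1_U\delta$ for some $H$-invariant function $\delta$ on $A/A[p^K]$. It remains to prove the following claim.
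\begin{quote}
Let $H_0\subset V\subset H$ with $[V:H_0]=p^j$. If $\delta$ is a $V$-invariant function on $A/A[p^{K_j}]$ and $\beta$ is a function on $A_V$, then $1_U\delta\beta\in\cA(V)$.
\end{quote}
We use induction on $j$. For $j=0$ the claim is a case of $(*_i)$.

Let $j>0$. Put $\bar A=A/A[p^{K_{j-1}}]$, and let $\nu$ be the norm map of $V/H_0$ on $\bar A$. On the fixed points $\bar A^V$ it is the $p^j$-th power map. Since $K_j=K_{j-1}+j$, two fixed points with the same norm have the same image in $A/A[p^{K_j}]$. So there is a function $\delta_0$ on $\bar A$ such that
\[
\delta=\delta_0\circ\nu\quad\text{on }\bar A^V.
\]
On $H_0$, the map $\nu$ agrees with the transfer $\ver:V\to\bar A$, which factors through $A_V$ by (F1). Therefore
\[
1_U(\delta_0\circ\nu)\beta=1_U\cdot(\delta_0\circ\ver)\beta\in\cA(V)
\]
by $(*_i)$.

The difference $\delta-\delta_0\circ\nu$ is $V$-invariant and vanishes on $\bar A^V$. So it is an integral combination of the characteristic functions of orbits $Va\subset\bar A$ for which the stabilizer $V'$ of $a$ is smaller than $V$. The set of elements of $U$ that map to $a$ satisfies the hypothesis of Lemma \ref{TI}, and
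\[
1_U1_{Va}\beta=\Ind_{V'}^V(1_U1_a\beta).
\]
Here $1_a$ is a $V'$-invariant function on $A/A[p^{K_{j-1}}]$, and $[V':H_0]\le p^{j-1}$. Hence $1_U1_a\beta\in\cA(V')$ by induction, and Lemma \ref{TI} finishes the proof.
\end{proof}

\section{Proof of the congruences.}

\textbf{The logarithmic congruences:} Let $\Conj(G)$ be the set of conjugacy classes of $G$, and let $\langle\ ,\ \rangle$ be the pairing of $R[1/p][\Conj(G)]$ with class functions. Define $\Psi(r[g])=\Fr(r)[g^p]$.

For a Galois equivariant homomorphism $f:\Rep(G)\to1+\mathfrak m$ there is a unique element $\log f\in R[1/p][\Conj(G)]$ with $\langle\log f,\sigma\rangle=\log f(\sigma)$ for all $\sigma$. Put
\[
\bL(f)=\log f-\tfrac1p\Psi(\log f),\qquad \bL(w)=\bL(\Det w).
\]
Suppose that $f(1)=1$ and $\bL(f)=0$. Then $\log f=p^{-n}\Psi^n(\log f)=0$ for large $n$, so $f$ takes values in $\mu_{p^\infty}$.

\begin{prop}\label{logcong}
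Let $f$ be a system as in Proposition \ref{frame}, with $f(1)=1$. Then $f(\Rep(G))\subset1+\mathfrak m$ and $\bL(f|_G)\in R[\Conj(G)]$.
\end{prop}
\begin{proof}
Let $k$ be the residue field of $R$ and $Z'=\Z[1/p,\mu_{p^\infty}]$. The reduction of $f$ modulo $\mathfrak m$ extends to a $Z'$-linear map $\bar f$ from the locally constant $Z'$-valued class functions on $\cG_S$ to $k^\times\otimes Z'$, which we write additively.

Since $f_H\in R[A_H]$, we have $\bar f(\Ind_H^\cG\chi)=\bar f(\Ind_H^\cG1)$ for $\chi\in Y_H$. Hence $\bar f(\Ind_H^\cG\beta)=\beta(1)\bar f(\Ind_H^\cG1)$ for every function $\beta$ on $A_H$. Let $\phi:\cG/N\to\Z$ be a class function, and write it as in \eqref{adams}. Comparing $n=1$ with a large power $n$ of $p$ gives
\[\bar f(\phi)=\bar f(\psi^n\phi)=\phi(1)\bar f(1)=0.\]
As $k^\times$ has no $p$-torsion, it follows that $f\equiv1$ modulo $\mathfrak m$ on $\Rep(\cG/N)$. In particular every $f_H$ is congruent to $1$ modulo the radical of $R[A_H]$.

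We may now take logarithms. For a class function $\phi:G\to\Z$, the identities \eqref{adams} with $n=1$ and $n=p$ give
\[
\langle\bL(f|_G),\phi\rangle=\langle\log f,\phi\rangle-\tfrac1p\Fr\langle\log f,\psi^p\phi\rangle
=\sum_j\Big\langle\tfrac1p\log\frac{f_{H_j}^{\,p}}{\Psi f_{H_j}},\,\beta_j\Big\rangle .
\]
In the commutative ring $R[A_H]$ we have $f_H^p\equiv\Psi f_H$ modulo $p$. So every term lies in $R$.
\end{proof}

\textbf{The torsion congruences:} In case (a) the argument of section 3, applied to a single step, gives the congruences studied in \cite{B1,RW1}.

\begin{prop}\label{torsion}
Assume (a), and let $f$ be a system as in Proposition \ref{frame}.
\begin{enumerate}
\item Let $H'\subset H$ be in $\cH$, of index $p$. For every $H$-invariant function $\delta:H'(G)^{ab}\to\Z$,
\[
\langle f_{H'},\delta\rangle\equiv\Fr\langle f_H,\delta\circ\ver\rangle\pmod p.
\]
\item If $f|_G$ takes values in $\mu_{p^\infty}$ and is trivial on linear characters, then $f|_G=1$.
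\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $\pi:A_{H'}\to A_H$ be induced by the inclusion, so that $\nu=\ver\circ\pi$ is the norm of $H/H'$. By (F3), $\delta$ is a function on $A_{H'}/A_{H'}[p]$. As before, $\delta=\delta_0\circ\nu$ on the fixed points, for some $\delta_0$. Since $f_{H'}$ is $H$-invariant, the other orbits contribute multiples of $p$. Hence
\[\langle f_{H'},\delta\rangle\equiv\langle\pi f_{H'},\delta_0\circ\ver\rangle\pmod p.\]
By Artin formalism, $\pi f_{H'}$ is the product of the twists of $f_H$ by the characters of $H/H'$. So $\pi f_{H'}\equiv f_H^p\equiv\Psi f_H$ modulo $p$. Finally $\delta_0(\ver(h)^p)=\delta(\ver h)$, because $\ver h$ is a fixed point.

(2) The image of $f_H$ in $R[H(G)^{ab}]$ has all its character values in $\mu_{p^\infty}$. By Fourier inversion its coefficients lie in $\Z[1/p]\cap R=\Z$, and the sum of their squares is $1$. So it is a group element $g_H$. Taking for $\delta$ the characteristic function of $g_{H'}$ in (1) gives $g_{H'}=\ver(g_H)$. Since $g_\cG=1$, all $g_H$ are trivial, and so $f|_G=1$.
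\end{proof}

The proof of (1) uses only that the measures are integral and satisfy Artin formalism. It does not use that they are units.

\textbf{The self-dual case:} Let $\iota$ be an automorphism of $R$, extended to $R_\infty$ so as to fix $\mu_{p^\infty}$. Put $f^\#(\sigma)=\iota f(\sigma^\vee)$ and $(\sum r_gg)^\#=\sum\iota(r_g)g^{-1}$, so that $\Det(w)^\#=\Det(w^\#)$.

Suppose that $t=f/\Det(w)$ takes values in $\mu_{p^\infty}$, and that $f^\#=\Det(x)f$. Galois equivariance gives $t(\sigma^\vee)=t(\sigma)^{-1}$, that is $t^\#=t^{-1}$. Hence
\begin{equation}\label{square}
t^2=\Det(w^\#w^{-1}x^{-1}).
\end{equation}
On a finite group $t$ has odd order, so it is a power of this determinant.

\section{Proof of the main theorems.}

Let $\cR$ be the completion of $\Lambda$ at the prime $(p)$. We give it the lift of Frobenius that raises the elements of $\Gamma$ to the $p$-th power.

\subsection{Explicit Results I; an arbitrary family.} We prove Theorem \ref{main1}.

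Choose an open central subgroup $Z\cong\Z_p$ of $G$, identify it with its image in $\Gamma$, and put $\bar G=G/Z$. Let $\cR_0\subset\cR$ be the completion of $W[[Z]]$ at $(p)$. Then $B=\cR_0\otimes_{W[[Z]]}\Lambda(G)$, and the map $g\mapsto\kappa(g)\bar g$ identifies it with the subring
\begin{equation}\label{graded}
B=\bigoplus_{g\in\bar G}\cR_g\,g\ \subset\ \cR[\bar G],\qquad \cR_g=\cR_0\kappa(g).
\end{equation}
On $\Rep(\bar G)$ the map $\Phi$ becomes $\Det$. Every irreducible Artin representation of $G$ is the twist of a representation of $\bar G$ by a character of $\Gamma$, and both $\Phi$ and $\cL$ commute with such twists. So it suffices to treat $\Rep(\bar G)$.

Let $S\supset S_0$ be as in Proposition \ref{frame}, for $\bar G$ and the bound in (L2). Each $P_v(\Frob_v)$ is a unit of $B$, because $\kappa(\Frob_v)$ has infinite order. By (L1) we may therefore replace $\cL_{S_0}$ by $f=\cL_S$.

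For $\chi\in X(H)$, the element $f(\Ind_{\ker\chi}^\cG1)$ is the product of the $f(\Ind_H^\cG\chi^j)$ over the distinct powers of $\chi$. Conjugate factors have the same valuation. By induction on the order of $\chi$, all of them are units of $\cR_\infty$. So $f$ is a system over $\cR$.

We claim that $f^{ab}=f_{\cG,\bar G^{ab}}$ lies in $\cR[\bar G^{ab}]$. In case (a) this follows from (F3) and Proposition \ref{frame}. In case (b), let $R'$ be the completed strict henselization of $\cR$; both $\Fr$ and $\iota$ extend to it. Apply Proposition \ref{logcong} and Lemma \ref{log}(2) to $\sigma\mapsto f(\sigma)/f(1)^{\dim\sigma}$. This gives $w\in R'[\bar G]^\times$ such that $f/\Det(w)$ takes values in $\mu_{p^\infty}$ on $\bar G$. By \eqref{square}, $f|_{\bar G}$ lies in $\Det(R'[\bar G]^\times)$. Hence $f^{ab}$ has coefficients in $R'\cap\cR[1/p]=\cR$, as claimed.

Since $f$ commutes with twisting by the characters of $\Gamma/Z$, the coefficient of $g$ in $f^{ab}$ lies in $\cR_g$. So $f^{ab}$ lifts to a unit of $B$. Dividing by its determinant, we may assume that $f^{ab}=1$.

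By Proposition \ref{logcong}, $\bL(f|_{\bar G})$ is integral. Its coefficient at $[g]$ lies in $\cR_g$, again by twisting, and its image in $\cR[\bar G^{ab}]$ is zero. Lemma \ref{log}(3) gives $w\in B^\times$, with trivial image in $\cR[\bar G^{ab}]$, such that $t=f/\Det(w)$ takes values in $\mu_{p^\infty}$ on $\bar G$. In case (a), $t=1$ by Proposition \ref{torsion}(2). In case (b), $t\in\Det(B^\times)$ by \eqref{square}. This proves Theorem \ref{main1}.\qed

\begin{rem}\label{sharp}
Let $M/\Q$ be a non-abelian extension of degree $p^3$ in which some prime $\ell\ne p$ has full decomposition group and ramification index $p^2$. Then $\ell\not\equiv1$ modulo $p^2$, so a generator $\tau$ of inertia has order $p$ in $\cG^{ab}$. Put
\[\cL_S(\sigma)=\prod_\chi\chi(\tau)^{\langle\sigma,\chi\rangle},\]
where $\chi$ runs over the linear characters of $\cG$.

For $H\ne\cG$, the linear constituents of a representation induced from a character of $H$ form a coset of a non-trivial $p$-group, or there are none. So this is a family with $P_v=1$, with $\theta=\tau$ for $H=\cG$ and $\theta=1$ otherwise. The transfer of $\tau$ to the inertia group of $M/\Q$ is $\tau^p\ne1$. The torsion congruence therefore fails, whereas it holds for determinants \cite{Wall}. Thus Theorem \ref{main1} does not extend to $MF^{\mathrm{cyc}}/F$ for $F=\Q$.
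\end{rem}

\subsection{Explicit Results II; elliptic curves.} We first check that the denominators are bounded uniformly in the tame conductor. This is the usual construction with modular symbols.

\begin{prop}\label{symbols}
For each finite $L\subset F(p)$ there is $c_L\in\C^\times$ with the following property. For every $S\supset S_0$ containing the places ramified in $L$, there is a $W$-valued measure $\theta$, on the Galois group of the maximal abelian pro-$p$ extension of $L$ unramified outside $S$, such that \eqref{interp} for $\sigma\eta=\Ind_L^F\chi$ equals $c_L\int\chi\,d\theta$.
\end{prop}
\begin{proof}
Local constants are inductive in degree zero \cite{Tate}. So it suffices to interpolate $L_S(E/L,\chi,1)\prod_{w\mid p}\gamma(r_w\chi_w)^{-1}$. By cyclic base change \cite{Langlands}, $E/L$ corresponds to a cuspidal representation $\Pi$.

Let $d$ be the number of infinite places of $L$, and let $Y_K$ be the locally symmetric space of level $K$ for $GL_2/L$. We use the following facts from \cite{Harder,Hida}; see also \cite[\S\S4--5]{BW}.
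\begin{itemize}
\item There is a $GL_2(\mathbb A_{L,f})$-equivariant map $\varphi\mapsto[\varphi]$ from the Whittaker model of $\Pi_f$ to $\varinjlim H^d_c(Y_K,\C)$, with sign $+$ at the real places. It can be scaled so that the new vector gives a class with coefficients in $\Z_p$ at its own level.
\item If $U\subset\widehat{\mathcal O}_L^\times$ is open and $\diag(U,1)\subset K$, the diagonal torus gives properly mapped $d$-cycles $Z_a$ in $Y_K$, indexed by the narrow ray classes $a$ modulo $U$.
\item If $U$ contains no root of unity of $L$ other than $1$, and $\varphi=\otimes\varphi_w$ has level $K$, then
\[
\sum_a\chi(a)\int_{Z_a}[\varphi]=c\prod_{w\nmid\infty}\int_{L_w^\times}\varphi_w(t)\chi_w(t)\,d^\times t .
\]
Here $\varphi_w(t)$ is the Kirillov function, $U$ has volume one, the product is understood by analytic continuation, and $c\ne0$ depends only on $\Pi$.
\end{itemize}

Start from the diagonal translate of the new vector whose Kirillov functions are $\varphi_w(t)=a(t)|t|1_{\mathcal O_w}(t)$, where $a(\cdot)$ denotes the coefficients of $L(E/L,s)$. For $w$ not above $S$ take $U_w=\mathcal O_w^\times$. The local integral is then the Euler factor at $s=1$.

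Let $w$ be above $S$, of residue characteristic $\ell\ne p$. The unipotent matrix $n(b)$ multiplies the Kirillov function by the additive character $\mathbf e_w(bt)$. So a combination of such matrices with coefficients in $\Z[1/\ell,\mu_{\ell^\infty}]\subset W$ turns $\varphi_w$ into the characteristic function of $1+\mathfrak p_w$. For small $U_w$ the local integral is $[1+\mathfrak p_w:U_w]$. This is a unit of $W$, and we divide by it.

For $w\mid p$, with uniformizer $\varpi$, apply
\[
\alpha_w^{-k}\,n(1)\diag(\varpi^k,1)\big(1-\alpha_w^{-1}\diag(\varpi^{-1},1)\big).
\]
The coefficients lie in $\Z_p$, and the levels of both translates contain $\diag(U_w,1)$ for $U_w=1+\mathfrak p_w^k$. The local integral becomes
\[\int_{\mathfrak p_w^{-k}}\mathbf e_w(t)\,\alpha_w^{\mathrm{ord}(t)}\chi_w(t)\,dt,\]
where $\mathcal O_w$ has volume one. For large $k$, Tate's local functional equation shows that this is $\gamma(r_w\chi_w)^{-1}$, up to a constant depending only on $w$.

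The resulting class has coefficients in $W$, so $\sum_a(\int_{Z_a}[\varphi])\,a$ has coefficients in $W$. For each finite quotient of the Galois group and large $k$, its image has the required character values. These images define $\theta$.
\end{proof}

Under the hypotheses of either part of Theorem \ref{main2}, $\cL_S(\Ind_L^F1)$ is a non-zero element of $\Lambda$. Hence $c_L\in W[1/p]$, and $\cL$ is a family, with $P_v(X)=\det(1-X\Frob_v\mid V^{I_v})$ and $V=T\otimes\Q_p$.

\textbf{The functional equation:} At $v\mid p$ the Weil--Deligne representation of $V$ is $r_v\oplus r_v^*$. Moreover $\gamma(r_v^*\otimes\sigma)\gamma(r_v\otimes\sigma^\vee)=1$, because $\det\sigma$ has odd order. At all other places the representations of $G$ are unramified. The complex functional equation therefore gives
\begin{equation}\label{fe}
\cL_{S_0}(\sigma)=c^{\dim\sigma}\,\Phi_\sigma(g\,e)\;\iota\cL_{S_0}(\sigma^\vee),\qquad
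e=\prod_{v\in S_0,\,v\nmid p}\frac{P_v(\Frob_v)}{P_v(\Frob_v^{-1})},
\end{equation}
for some $g\in G$ and some constant $c$. Taking $\sigma=1$ shows that $c\in W^\times$. Part (1) of Theorem \ref{main2} now follows from Theorem \ref{main1}.

\textbf{Proof of Theorem \ref{main2}(2):} We use three standard properties of Selmer complexes, see \cite[\S\S1.6, 4.1]{FK} and \cite{Nekovar}.
\begin{enumerate}
\item[(S1)] The complex $C_S(G')$ is perfect for every quotient $G'$ of $\cG_S$, and its formation commutes with change of coefficients.
\item[(S2)] For $v\notin S$, the complex $C_{S\cup\{v\}}(G')$ is an extension of $C_S(G')$ by the complex $1-\Frob_v:\mathbb T\to\mathbb T$, placed in degrees $1$ and $2$.
\item[(S3)] By Poitou--Tate duality, $R\mathrm{Hom}(C_S(G'),\Z_p[[G']])^\#[-3]$ is the complex obtained from $C_S(G')$ by omitting the local terms at $v\nmid p$.
\end{enumerate}

\emph{Step 1: the algebraic element.} The hypothesis on the Selmer group, with (S2), implies that $C_S(\Gamma)\otimes^{\mathbf L}\mathrm{Frac}(\Fp[[\Gamma]])$ is acyclic. The ring $\Z_p[[G]]_\fS$ is local with this residue field, so $C_{S_0}(G)$ becomes acyclic over it. Represent $C_{S_0}(G)$ by a finite complex of based free modules, and let $a\in K_1(\Z_p[[G]]_\fS)$ be its torsion, normalized so that $\partial a=[C_{S_0}(G)]$. Then $\Phi_\sigma(a)$ generates the characteristic ideal of $C_{S_0}(\sigma)$. By (MC),
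\[
u(\sigma)=\cL_{S_0}(\sigma)/\Phi_\sigma(a)
\]
is a unit of $\Lambda[\mu_{p^\infty}]$. Let $f(\sigma)\in W_\infty^\times$ be its value at the trivial character of $\Gamma$. Its value at $\eta$ is then $f(\sigma\eta)$.

It suffices to find $w\in\Lambda(G)^\times$ with $f=\Det(w)$ on $\Rep(G)$. For then $u(\sigma)=\Phi_\sigma(w)$, and $\xi=aw$ has the required properties. Multiplying $\Omega$ by a unit of $W$, we may assume that $f(1)=1$.

\emph{Step 2: integrality of the logarithm.} Let $\bar G$ be a finite quotient of $G$. Let $S\supset S_0$ be as in Proposition \ref{frame}, for $\bar G$ and the bound $m$ in (L2). Represent $C_S(\cG_S)$ by a finite complex of based free modules. Its specializations along $\sigma\kappa$ and along $\Ind_H^\cG\cR[A]\otimes\kappa$ are acyclic over $\cR_\infty$ and $\cR[A]$ respectively, because their reductions are successive extensions of acyclic complexes. Their torsions form a system $a_S$ over $\cR$ with bound $0$.

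Hence $u_S=\cL_S/a_S$ is a system over $\cR$ with bound $m$. By (MC) its values are units of $\Lambda[\mu_{p^\infty}]$. So the coefficients of $p^{m(H)}(u_S)_{H,A}$ lie in $\cR\cap\Lambda[1/p]=\Lambda$. Evaluating at the trivial character of $\Gamma$ gives a system over $W$ with bound $m$. By (S2), its restriction to $\bar G$ differs from $f$ by an element of $\Det(W[\bar G]^\times)$.

Proposition \ref{logcong} and Lemma \ref{log}(1) now show that $\bL(f|_{\bar G})$ is defined and integral. Apply Lemma \ref{log}(2) successively along a cofinal sequence of quotients $\bar G$. We obtain $w_1\in\Lambda(G)^\times$ such that $t=f/\Det(w_1)$ takes values in $\mu_{p^\infty}$ on all of $\Rep(G)$.

\emph{Step 3: the roots of unity.} Let $v\in S_0$ with $v\nmid p$. As $v$ is unramified in $G$, the complex $R\Gamma(F_v,\mathbb T)$ is obtained by extension of scalars from the commutative Iwasawa algebra of the closure of $\langle\Frob_v\rangle$. Over that ring its $H^1$ and $H^2$ have characteristic ideals generated by $P_v(\Frob_v)$ and $P_v(\Frob_v^{-1})$ respectively. So (S3) gives $a\equiv e\,a^\#$ modulo $K_1(\Z_p[[G]])$.

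Comparing with \eqref{fe}, we find $f^\#=\Det(x)f$ for some $x\in\Lambda(G)^\times$. By \eqref{square}, $t^2=\Det(x')$ for some $x'\in\Lambda(G)^\times$, whose augmentation is $t(1)^2=1$. The binomial series gives a square root $w_2$ of $x'$. The functions $t$ and $\Det(w_2)$ take values in $1+\mathfrak m$ and have the same square, so they are equal. Hence $f=\Det(w_1w_2)$.\qed

\section{Appendix.}

We record the properties of the group logarithm that were used above. The method is that of Oliver and Taylor \cite[Ch.~6]{Oliver}; for Iwasawa algebras compare \cite{Kakde,RW2}. Here $G$ is a finite $p$-group and $I_G$ is the augmentation ideal of $R[G]$.

\begin{lem}\label{log}\
\begin{enumerate}
\item If $w\in1+I_G$, then $\bL(w)\in R[\Conj(G)]$.
\item Suppose that the residue field of $R$ is separably closed. Let $y\in R[\Conj(G)]$, let $G'$ be a quotient of $G$, and let $w'\in1+I_{G'}$ be such that $\bL(w')$ is the image of $y$. Then $w'$ lifts to $w\in1+I_G$ with $\bL(w)=y$.
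\item Let $B\subset\cR[G]$ be a ring of the form \eqref{graded}. Let $y\in\bigoplus_{[g]}\cR_g[g]$ have trivial image in $\cR[G^{ab}]$. Then $y=\bL(w)$ for some $w\in B^\times$ with image $1$ in $\cR[G^{ab}]$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is \cite[Theorem 6.2]{Oliver}, and for general $R$ it is in \cite[\S3]{CPT}.

In (2) put $B=R[G]$. In both (2) and (3), let $J$ be the radical of $B$ and let $C$ be the image of $B$ in $R[\Conj(G)]$. We use induction on $|G|$, dividing by a central element $z$ of order $p$. In (2) we take $z$ in the kernel of $G\to G'$. In (3) we take $z=[a,b]$ with $a$ in the kernel $G_1$ of $G\to\Gamma/Z$. Such a $z$ exists when $G$ is non-abelian. Indeed $[G,G]=[G_1,G]$, so the last non-trivial term of the lower central series contains a commutator $[a,b]\neq1$ with $a\in G_1$, and we replace $b$ by a suitable power.

Lift a solution for $G/\langle z\rangle$ to $B$. By (1), the error lies in the kernel of the projection of $C$, which is $(1-z)C$. So it suffices to show that the group $M=\bL(1+(1-z)B)$ contains $(1-z)C$. Since $\Psi$ kills $(1-z)C$, on $1+(1-z)B$ the map $\bL$ is the logarithm followed by the projection to conjugacy classes.

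We have $(1-z)^p=-p(1-z)\epsilon$, with $\epsilon\in\Z_p[z]$ and $\epsilon\equiv1$ modulo $1-z$. Hence $(1-z)^n/n!\in(1-z)\Z_p[z]$ for all $n\geq 1$. The exponential therefore converges on $(1-z)J$, and $M$ contains the image of $(1-z)J$. The same formula gives, for $x\in B$,
\[
\log\big(1+(1-z)x\big)\equiv(1-z)(x-x^p)\pmod{(1-z)J}.
\]
In (2), the map $x\mapsto x-x^p$ is surjective on $B/J$, and we are done.

In (3), let $x=rg$ with $r\in\cR_g$. Modulo $M$, the class of $(1-z)x$ equals that of $(1-z)x^p$. Iterating, it equals that of $(1-z)r'$, where $r'=x^{|G|}\in\cR_0$. Since $a$ and $za$ are conjugate, this is the class of $(1-z)r'(1-a)$, which lies in $(1-z)J$.
\end{proof}

\end{document}
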